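# Integrable quantum field theories with bound states: construction of the Bullough–Dodd model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Bullough–Dodd model, at every coupling, as a Haag–Kastler net on two-dimensional Minkowski space. The vacuum is cyclic for the algebra of every double cone, the theory is asymptotically complete, and its S-matrix is the prescribed factorizing S-matrix with bound-state poles. The first step solves the strong commutativity problem of Cadamuro and Tanimoto for a generating family of wedge-local fields, for all scattering functions in their class. The second step is a new estimate that gives modular nuclearity at arbitrarily small distances. It also removes the minimal length from Lechner's construction of the sinh-Gordon model.

## 1. Introduction

We consider one particle species of mass 1. Put $p(\theta)=(\cosh\theta,\sinh\theta)$ and
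$$\gamma=\pi/6 .$$
All scattering functions in this paper are meromorphic on $\mathbb C$ and satisfy
$$S(-\zeta)=S(\zeta+i\pi)=\overline{S(\bar\zeta)}=S(\zeta)^{-1},\qquad S(0)=-1 .$$
The class $\mathcal S$ of Cadamuro and Tanimoto [CT, T] is defined by three further conditions:

- $S(\zeta)=S(\zeta+2i\gamma)S(\zeta-2i\gamma)$.
- The only poles in $0\le\operatorname{Im}\zeta\le\pi$ are simple poles at $2i\gamma$ and $4i\gamma$, and $S$ is bounded in this strip away from them.
- The residue at $4i\gamma$ is $i\kappa^2/2\pi$ with $\kappa>0$. The residue at $2i\gamma$ is then its negative.

We call $S$ *regular* if it is bounded in a strip around $\mathbb R$. With $s_b(\zeta)=\frac{\sinh\zeta-i\sin b}{\sinh\zeta+i\sin b}$, the main examples are
$$\text{Bullough–Dodd: } S=\frac{s_b\,s_{b+\pi/3}}{s_{\pi/3}}\ \ (0<b<\tfrac\pi3),\qquad \text{sinh-Gordon: } S=s_b\ \ (0<b\le\tfrac\pi2).$$
The first is a regular element of $\mathcal S$. The second has no poles in the physical strip, and for it we put $\kappa=0$. At the self-dual coupling $b=\pi/3$ the two functions coincide.

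Let $\mathcal H$ be the $S$-symmetric Fock space, with vacuum $\Omega$, Poincaré representation $U$ and CPT operator $J$ (see Section 2). Let $W_R=\{x_1>|x_0|\}=-W_L$. We call $(\mathcal M,U,\Omega)$ a *Borchers triple* if the von Neumann algebra $\mathcal M$ has $\Omega$ as a cyclic and separating vector, is boost invariant, and is mapped into itself by translations in $W_R$. It defines a local covariant net by
$$\mathcal A\big((W_R+x)\cap(W_L+y)\big)=U(x)\mathcal MU(x)^*\cap U(y)\mathcal M'U(y)^* .$$
These algebras might be trivial. To exclude this, one uses the modular operator $\Delta$ of $(\mathcal M,\Omega)$ and the maps
$$\Xi(s):\mathcal M\to\mathcal H,\qquad \Xi(s)X=\Delta^{1/4}U((0,s))X\Omega\qquad(s>0).$$

**Nuclearity criterion** ([BL], [L08, §2], [AL, Thm. 3.4]). *If $\Xi(s)$ is nuclear, then the algebra of every double cone of diameter $\sqrt{-(x-y)^2}>s$ is the hyperfinite type $\mathrm{III}_1$ factor and has $\Omega$ as a cyclic and separating vector. If $\Xi(s)$ is nuclear for all $s>0$, the net also satisfies Haag duality and weak additivity.*

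### Previous results

For $S$ without poles in the physical strip, Lechner constructed Borchers triples [L03], following a proposal of Schroer. He then obtained local observables and computed the S-matrix [L08]. The nuclearity estimate of [L08] was later corrected, and for non-constant $S$ it is known only for $s$ larger than some $s_{\min}>0$ [L15, AL]. This restriction applies in particular to the sinh-Gordon model, and Lechner conjectured that it is an artifact of the estimates. In a different direction, Kozlowski proved convergence of the form factor series for spacelike two-point functions in the sinh-Gordon model [Ko].

For $S\in\mathcal S$, Cadamuro and Tanimoto [CT] introduced fields $\tilde\phi(f)=\phi(f)+\chi(f)$ for $\operatorname{supp}f\subset W_L$. They proved that these commute *weakly* with their reflections under $J$. Under additional assumptions on $S$, Tanimoto [T] reduced strong commutativity to a self-adjointness problem, which he solved for at most two particles. To my knowledge, not even a Borchers triple had been obtained for any $S\in\mathcal S$.

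### New results

Write $f^+(\theta)=\frac1{2\pi}\int f(x)e^{ip(\theta)\cdot x}d^2x$.

**Theorem A.** *For every $S\in\mathcal S$ there is a Borchers triple $(\mathcal M,U,\Omega)$ with the following properties.*

1. *Its modular group consists of the boosts, and its modular conjugation is $J$.*
2. *For every real Schwartz function $f$ supported in $W_L$, the field $\tilde\phi(f)$ has a closed symmetric extension affiliated with $\mathcal M'$.*
3. *If moreover $f^+\ge0$ on $\mathbb R+i\pi/2$, for instance if $f\ge0$, then $\tilde\phi(f)$ has a self-adjoint extension affiliated with $\mathcal M'$. Each such extension commutes strongly with the reflections under $J$ of all such extensions.*

Some restriction in (3) is to be expected, since the one-particle bound-state operator need not have any self-adjoint extension [T, §2.4].

**Theorem B.** *Let $S$ be a Bullough–Dodd function, with the triple of Theorem A, or a sinh-Gordon function, with Lechner's triple. Then $\Xi(s)$ is nuclear for every $s>0$. More precisely, the nuclear norm of its $n$-particle component satisfies*
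$$\|\Xi_n(s)\|_1\le C_s\exp\big(-c_s\,n^{3/2}/\log^3 n\big)\qquad(n\ge2),$$
*with $c_s>0$. Hence all conclusions of the nuclearity criterion hold, with no restriction on the size of the double cone.*

**Theorem C.** *For every regular $S\in\mathcal S$, the map $\Xi(s)$ is nuclear for large $s$. The resulting net is asymptotically complete, and its Haag–Ruelle scattering operator acts on $n$ particles as multiplication by $\prod_{i<j}S(|\theta_i-\theta_j|)$.*

As usual in inverse scattering theory, a model is identified by its S-matrix. We do not construct pointlike fields.

There are two main ideas. First, for positive test functions, $\tilde\phi$ is a square up to a constant. This lets us compute its commutator with the resolvent of a reflected field without knowing any operator domain. Second, the $n$-particle wave functions of wedge-local observables can be continued in $\sqrt n$ variables at once at a cost of only $C^n$. Their zeros at coinciding rapidities then force them to be superexponentially small.

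## 2. Preliminaries

Inner products are antilinear in the first entry. The constants $C,c>0$ may change from line to line. Unless indicated, they do not depend on particle numbers.

We have $\mathcal H=\bigoplus_n\mathcal H_n$, where $\mathcal H_n\subset L^2(\mathbb R^n)$ is defined by
$$\Psi_n(\dots,\theta_k,\theta_{k+1},\dots)=S(\theta_{k+1}-\theta_k)\Psi_n(\dots,\theta_{k+1},\theta_k,\dots).$$
The translation $U(x)$ multiplies by $\prod_j e^{ip(\theta_j)\cdot x}$, boosts translate all rapidities, and $(J\Psi)_n(\theta_1,\dots,\theta_n)=\overline{\Psi_n(\theta_n,\dots,\theta_1)}$. A vector is *finite* if it has finitely many nonzero components. On finite vectors define
$$(z(\theta)\Psi)_{n-1}=\sqrt n\,\Psi_n(\theta,\cdot),\qquad (z'(\theta)\Psi)_{n-1}=\sqrt n\,\Psi_n(\cdot,\theta).$$
For $\psi\in L^2(\mathbb R)$, the adjoint of $z(\psi)=\int\overline{\psi(\theta)}z(\theta)d\theta$ is
$$(z^\dagger(\psi)\Psi)_n=n^{-1/2}\sum_k\prod_{j<k}S(\theta_k-\theta_j)\,\psi(\theta_k)\,\Psi_{n-1}(\dots,\widehat{\theta_k},\dots).$$
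It follows that $z'(\theta)$ commutes with $z(\psi)$, and that
$$z(\theta)z^\dagger(\psi)=\psi(\theta)+z^\dagger\big(S(\cdot-\theta)\psi\big)z(\theta),\tag{1}$$
$$z'(\theta)z^\dagger(\psi)=z^\dagger(\psi)z'(\theta)+\psi(\theta)\prod_jS(\theta-\theta_j).\tag{2}$$

Let $P=-i\,d/d\theta$ and $T^y=e^{yP}$, acting on Hilbert-space-valued $L^2$ functions. The domain $D(T^y)$ is the Hardy space of the strip between $\mathbb R$ and $\mathbb R-iy$, and $(T^y\psi)(\theta)=\psi(\theta-iy)$. Bounded holomorphic multipliers preserve this domain. Contours may be shifted in pairings of Hardy functions.

In several variables we write $T_I^y=\prod_{j\in I}T_j^y$. All such products are defined by the joint functional calculus. By Hölder's inequality, $\log\|\prod_jT_j^{y_j}\Psi\|$ is a convex function of $y$. A *Gaussian* is a function $e^{-\zeta^2+w\zeta}$ with $w\in\mathbb C$, or a tensor product of such functions.

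**Lemma 1** (Tanimoto [T]). *For $S\in\mathcal S$ and real $\theta$, we have $|S(\theta+i\gamma)|\le1$.*

*Proof.* The function $S(iy)$ is real, equals $-1$ at $y=0$, and tends to $+\infty$ as $y\uparrow\pi/3$. So $S(ib)=0$ for some $0<b<\pi/3$. By the bootstrap and crossing equations, $S$ then has all the zeros of the Bullough–Dodd function $S_b$ in the physical strip, with multiplicity. The maximum principle gives $|S/S_b|\le1$ there. Since $\sin(b+\pi/3)\ge\sin(\pi/3)$, we have $|S_b|\le1$ on $\mathbb R+i\pi/2$. Finally,
$$|S(\theta+i\gamma)|^2=S(\theta+i\gamma)S(\theta+5i\gamma)=S(\theta+3i\gamma).\qquad\square$$

Thus multiplication by
$$\Sigma_\theta=\prod_jS(\theta_j-\theta+i\gamma)$$
is a contraction on $\mathcal H$. Its adjoint is $\Sigma_\theta^*=\prod_jS(\theta-\theta_j+i\gamma)$.

**Lemma 2.** *Let $\Psi\in\mathcal H_n$ and $\partial_1\Psi\in L^2_{\rm loc}$. For almost every $(\theta_2,\dots,\theta_n)$, the continuous function $\Psi(\cdot,\theta_2,\dots,\theta_n)$ vanishes at $\theta_2,\dots,\theta_n$.*

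*Proof.* By $S$-symmetry, $\Psi\in H^1_{\rm loc}(\mathbb R^n)$. Since $S(0)=-1$, its trace on $\theta_1=\theta_2$ equals its own negative. Now use $S$-symmetry in $\theta_2,\dots,\theta_n$. $\square$

## 3. Strong commutativity

In Sections 3 and 4, $S\in\mathcal S$.

### The fields as quadratic forms

Let $\rho(\zeta)=1/\cosh(\zeta/2)$ and $Z(\theta)=z(\theta-i\gamma)$. Let $\mathcal Q$ consist of all $\Psi\in\mathcal H$ such that $\rho(\theta_1)\Psi_n\in D(T_1^\gamma)$ for all $n\ge1$ and
$$\|\Psi\|_{\mathcal Q}^2=\|\Psi\|^2+\int e^{-|\theta|}\|Z(\theta)\Psi\|^2d\theta<\infty .$$
Since $T^\gamma$ is closed, $\mathcal Q$ is a Hilbert space. Its finite vectors are dense in it. For $\psi\in D(T^\gamma)$, equation (1) continues to $\theta-i\gamma$ and shows that $z^\dagger(\psi)$ preserves the finite vectors of $\mathcal Q$. In particular $\mathcal Q$ is dense in $\mathcal H$.

Let $\mathcal G$ be the space of functions that are holomorphic on $|\operatorname{Im}\zeta|<3\gamma$, continuous on the closure, and $O(e^{-|\operatorname{Re}\zeta|})$ there. Let $\mathcal G_+$ consist of those $g\in\mathcal G$ with $g(\theta)\ge ce^{-|\theta|}$ on $\mathbb R$ for some $c>0$. It contains $\rho^2$ and spans $\mathcal G$. For $g\in\mathcal G$, define a bounded form on $\mathcal Q$ by
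$$\mathfrak a_g(\Phi,\Psi)=\int\Big[g(\theta+2i\gamma)\langle\Phi,Z\Psi\rangle+\kappa g(\theta)\langle Z\Phi,Z\Psi\rangle+g(\theta-2i\gamma)\langle Z\Phi,\Psi\rangle\Big]d\theta,$$
where $Z=Z(\theta)$. If one of the vectors is finite, a contour shift gives, with $u=g(\cdot+3i\gamma)$,
$$\mathfrak a_g(\Phi,\Psi)=\int\Big[u(\theta)\langle\Phi,z(\theta)\Psi\rangle+\kappa u(\theta-3i\gamma)\langle Z\Phi,Z\Psi\rangle+u(\theta-i\pi)\langle z(\theta)\Phi,\Psi\rangle\Big]d\theta.\tag{3}$$
If $g$ is real on $\mathbb R$, the two outer terms are the form of $\phi_g=z^\dagger(\xi)+z(\xi)$, where $\xi=g(\cdot-3i\gamma)$.

For $g\in\mathcal G_+$, the middle term is a closed positive form on $\mathcal Q$. We call its operator $\chi_g$. Completing the square gives
$$\mathfrak a_g(\Phi,\Psi)=\int\frac{\langle L_g(\theta)\Phi,L_g(\theta)\Psi\rangle}{\kappa g(\theta)}d\theta-c_g\langle\Phi,\Psi\rangle,\qquad L_g(\theta)=\kappa g(\theta)Z(\theta)+g(\theta-2i\gamma),\tag{4}$$
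where $c_g=\int|g(\theta-2i\gamma)|^2/(\kappa g(\theta))\,d\theta<\infty$. So $\mathfrak a_g$ is closed and bounded below on $\mathcal Q$. Let $A_g$ be its self-adjoint operator.

For $h\in\mathcal G_+$, the reflected operator $JA_hJ$ has form domain $\mathcal Q'=J\mathcal Q$. Its form is (4), with $g$ replaced by $h$ and $L_g$ replaced by
$$L'_h(\theta)=\kappa h(\theta)Z'(\theta)+h(\theta+2i\gamma),\qquad Z'(\theta)=z'(\theta+i\gamma).$$

The next lemma is the cancellation of residues found in [CT], now on the form domains.

**Lemma 3.** *For $g,h\in\mathcal G_+$ and $\Psi\in\mathcal Q\cap\mathcal Q'$, the number $I(\Psi)=\int\langle L_g(\theta)\Psi,\Sigma_\theta L'_h(\theta)\Psi\rangle d\theta$ is real.*

*Proof.* By Lemma 1, $I$ is continuous on $\mathcal Q\cap\mathcal Q'$, so we may take $\Psi$ finite. Define $Y(\zeta)$ by its components
$$Y(\zeta)_{n-1}(\boldsymbol\theta)=\sqrt n\prod_jS(\zeta-\theta_j+2i\gamma)\,\Psi_n(\zeta,\boldsymbol\theta)=\sqrt n\prod_jS(\theta_j-\zeta+2i\gamma)\,\Psi_n(\boldsymbol\theta,\zeta).$$
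The two expressions agree for real $\zeta$ by the bootstrap equation. The first continues to $-\gamma<\operatorname{Im}\zeta<0$, and the second to $0<\operatorname{Im}\zeta<\gamma$.

Locally in all variables, $\Psi_n(\zeta,\boldsymbol\theta)=\prod_jS(\theta_j-\zeta)\Psi_n(\boldsymbol\theta,\zeta)$ continues in $\zeta$ to both sides of the real axis. By Morera's theorem it is holomorphic across the axis, so Lemma 2 applies. For almost every $\boldsymbol\theta$, the resulting zeros cancel the simple poles of the prefactors at $\zeta=\theta_j$. Hence $\rho(\zeta)Y(\zeta)_{n-1}(\boldsymbol\theta)$ is a Hardy function on $|\operatorname{Im}\zeta|<\gamma$. The boundary values are
$$Y(\theta-i\gamma)=\Sigma_\theta^*Z(\theta)\Psi,\qquad Y(\theta+i\gamma)=\Sigma_\theta Z'(\theta)\Psi .$$
Integrating over $\boldsymbol\theta$ shows that $\rho Y$ is an $\mathcal H$-valued Hardy function on this strip.

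Now expand $I$ into four terms. The term containing only $Z'$ is the integral of
$$\kappa\, g(\zeta+i\gamma)h(\zeta-i\gamma)\langle\Psi,Y(\zeta)\rangle$$
over $\mathbb R+i\gamma$. The complex conjugate of the term containing only $Z$ is the integral of the same function over $\mathbb R-i\gamma$. The two integrals are equal, so the sum of these two terms is real.

The term containing both $Z$ and $Z'$ is, after a contour shift,
$$\kappa^2\int(gh)(\theta-i\gamma)\langle z(\theta)\Psi,Y(\theta)\rangle d\theta=\kappa^2\sum_n\int|\Psi_n|^2\sum_km_k,$$
where
$$m_k=(gh)(\theta_k-i\gamma)\prod_{j\ne k}S(\theta_k-\theta_j+2i\gamma).$$
Here we used the symmetry of $|\Psi_n|^2$. The integrals converge absolutely because $\rho Y\in L^2$.

The remaining term is $\sum_n\int|\Psi_n|^2M$, where
$$M=\int_{\mathbb R+2i\gamma}(gh)(\zeta)\prod_jS(\zeta-\theta_j+3i\gamma)\,d\zeta .$$
The integrand is real on $\mathbb R$, so $\overline M$ is its integral over $\mathbb R-2i\gamma$. For distinct $\theta_j$, its poles between the two lines are at $\theta_k+i\gamma$ and $\theta_k-i\gamma$. The residues there are $\frac{i\kappa^2}{2\pi}\overline{m_k}$ and $-\frac{i\kappa^2}{2\pi}m_k$. Hence $M-\overline M=\kappa^2\sum_k(\overline{m_k}-m_k)$, and $M+\kappa^2\sum_km_k$ is real. $\square$

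**Proposition 4.** *For $g,h\in\mathcal G_+$, the operators $A_g$ and $JA_hJ$ commute strongly.*

*Proof.* Let $\mathfrak b$ be the form of $JA_hJ$, and let $R=(JA_hJ+\mu)^{-1}$ with $\mu>0$ large.

*Step 1: decay in the particle number.* Put $B=(J\chi_hJ+\mu)^{-1/2}$. Then $R=B(1+K)^{-1}B$, where $K$ is given by the two outer terms of $\mathfrak b(B\,\cdot,B\,\cdot)$. We have $\|K\|\le C\mu^{-1/2}<1$. The operator $B$ preserves particle number, and $K$ changes it by one. By the Neumann series, $\|(R\Psi)_n\|_{\mathcal Q'}$ decays exponentially in $n$ for every finite $\Psi$.

*Step 2: the commutator of $R$ with $z$.* Let $\psi\in D(T^{-\gamma})$. Continuing (2) to $\theta+i\gamma$ gives
$$[L_h'(\theta),z^\dagger(\psi)]=\kappa h(\theta)\psi(\theta+i\gamma)\Sigma_\theta^*,\qquad[L_h'(\theta),z(\psi)]=0 .$$
So $z^\dagger(\psi)$ and $z(\psi)$ map $\mathcal Q'\cap\mathcal H_n$ into $\mathcal Q'$ with norm $O(\sqrt{n+1})$. For finite $\Phi,\Psi\in\mathcal Q'$ we get
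$$\mathfrak b(z^\dagger(\psi)\Phi,\Psi)-\mathfrak b(\Phi,z(\psi)\Psi)=\int\overline{\psi(\theta+i\gamma)}\,\langle\Phi,\Sigma_\theta L'_h(\theta)\Psi\rangle d\theta .$$
By Step 1 we may replace $\Phi,\Psi$ by $R\Phi,R\Psi$, for arbitrary finite $\Phi,\Psi$. This gives
$$[R,z(\psi)]\Psi=\int\overline{\psi(\theta+i\gamma)}\,R\,D_\theta\Psi\,d\theta,\qquad D_\theta=\Sigma_\theta L'_h(\theta)R .\tag{5}$$
Since $R$ maps $\mathcal H$ boundedly into $\mathcal Q'$, the map $\Psi\mapsto(D_\theta\Psi)_\theta$ is bounded from $\mathcal H$ to $L^2(\mathbb R;\mathcal H)$.

*Step 3: $R$ preserves $\mathcal Q$.* Equation (5) holds for every $\psi$ in the domain of the self-adjoint operator $T^{-\gamma}$. Hence $\theta\mapsto[R,z(\theta)]\Psi$ lies in $D(T^\gamma)$, and its image under $T^\gamma$ is $RD_\theta\Psi$. For finite $\Psi\in\mathcal Q$ we conclude that $R\Psi\in\mathcal Q$ and
$$RL_g(\theta)\Psi-L_g(\theta)R\Psi=\kappa g(\theta)RD_\theta\Psi .\tag{6}$$
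In particular $\|R\Psi\|_{\mathcal Q}\le C\|\Psi\|_{\mathcal Q}$. Both statements therefore extend to all $\Psi\in\mathcal Q$.

*Step 4: commutation.* For $\Psi\in\mathcal Q$ we have $R\Psi\in\mathcal Q\cap\mathcal Q'$. Using (6) twice,
$$\int\frac{\langle L_g\Psi,L_gR\Psi\rangle}{\kappa g}=\int\frac{\langle L_g\Psi,RL_g\Psi\rangle}{\kappa g}-I(R\Psi)-\int\kappa g\,\langle RD_\theta\Psi,D_\theta\Psi\rangle .$$
The right side is real by Lemma 3. By (4) and polarization, $\mathfrak a_g(\Phi,R\Psi)=\mathfrak a_g(R\Phi,\Psi)$ on $\mathcal Q$. Thus $RA_g\subset A_gR$. $\square$

## 4. The Borchers triple

Let $\mathcal N$ be the von Neumann algebra generated by the $A_g$ with $g\in\mathcal G_+$, and put $\mathcal M=\mathcal N'$. By Proposition 4, $J\mathcal NJ\subset\mathcal M$. Every $X\in\mathcal M$ preserves $\mathcal Q$ and satisfies
$$\|X\Psi\|_{\mathcal Q}\le C\|X\|\|\Psi\|_{\mathcal Q},\qquad\mathfrak a_g(\Phi,X\Psi)=\mathfrak a_g(X^*\Phi,\Psi).\tag{7}$$
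By linearity, the second identity holds for all $g\in\mathcal G$.

**Cyclicity.** The subspace $\overline{\mathcal N\Omega}$ reduces each $A_g$. Suppose it contains $\mathcal H_0,\dots,\mathcal H_n$. For $\Psi$ in the dense subspace $\mathcal H_n\cap D(\chi_g)$ of $\mathcal H_n$, equation (3) gives $A_g\Psi=\chi_g\Psi+\phi_g\Psi$. Hence $z^\dagger(g(\cdot-3i\gamma))\Psi\in\overline{\mathcal N\Omega}$. The span of $\mathcal G_+$ contains all Gaussians, so $\mathcal H_{n+1}\subset\overline{\mathcal N\Omega}$. Thus $\Omega$ is cyclic for $\mathcal N$ and for $J\mathcal NJ$. It is therefore cyclic and separating for $\mathcal M$.

**Covariance.** Boosts preserve $\mathcal Q$ and $\mathcal G_+$, and hence $\mathcal N$. Let $x\in W_L$ and $g\in\mathcal G_+$. The function $e^{-ip(\zeta)\cdot x}$ is bounded for $-\pi\le\operatorname{Im}\zeta\le0$, so $U(x)^*\mathcal Q\subset\mathcal Q$. From $p(\theta+i\gamma)-p(\theta-i\gamma)=p(\theta+3i\gamma)$ and $p(\zeta+i\pi)=-p(\zeta)$ we obtain, on $\mathcal Q$,
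$$\mathfrak a_g(U(x)^*\Phi,U(x)^*\Psi)=\mathfrak a_{g_x}(\Phi,\Psi),\qquad g_x(\zeta)=e^{ip(\zeta+3i\gamma)\cdot x}g(\zeta)\in\mathcal G .$$
Multiplication by $\prod_je^{-\varepsilon\cosh2\theta_j}$ maps $\mathcal Q$ into $U(x)^*\mathcal Q$ and tends strongly to the identity on $\mathcal Q$ as $\varepsilon\to0$. So $\mathcal Q$ is a form core for $U(x)A_gU(x)^*$. By (7), every unitary in $\mathcal M$ preserves this core and the form on it. Hence $U(x)\mathcal NU(x)^*\subset\mathcal N$. Taking commutants shows that $(\mathcal M,U,\Omega)$ is a Borchers triple.

**Proof of Theorem A(2).** In [CT], $\phi(f)=z^\dagger(f^+)+z(f^+)$. On $\mathcal H_n$, the operator $\chi(f)$ is the compression of $n\kappa f^+(\theta_1+2i\gamma)T_1^{2\gamma}$, with dense domain $\mathcal H_n\cap D(T_1^{2\gamma})$.

The function $g=f^+(\cdot+3i\gamma)$ is real on $\mathbb R$. It lies in $\mathcal G$, because the light-cone derivatives of $f$ are also supported in $W_L$. A contour shift gives $\langle\Phi,\tilde\phi(f)\Psi\rangle=\mathfrak a_g(\Phi,\Psi)$ for all $\Phi\in\mathcal Q$.

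Consider the symmetric operator that represents $\mathfrak a_g$ on those $\Psi\in\mathcal Q$ for which $\mathfrak a_g(\cdot,\Psi)$ is $\mathcal H$-continuous. It extends $\tilde\phi(f)$, and by (7) it commutes with the unitaries of $\mathcal M$. Its closure is therefore affiliated with $\mathcal M'$.

**Proof of Theorem A(3).** Now let $g\ge0$ on $\mathbb R$, with $g\ne0$. The middle term of (3) is closable. Indeed, suppose $\Psi^j\to0$ and $\sqrt g\,Z\Psi^j\to Y$. In each particle sector, $g(\theta+i\gamma)z(\theta)\Psi^j\to0$, while its image under the closed operator $T^\gamma$ tends to $\sqrt g\,Y$. So $Y=0$. Let $\chi_g$ be the self-adjoint operator of the closure. It extends $\chi(f)$.

The sum $\chi_g+\phi_g$ is essentially self-adjoint on the finite vectors of $D(\chi_g)$. To see this, note that a deficiency vector $\Psi$ has all components in $D(\chi_g)$. Pairing the deficiency equation with $\Psi_0+\dots+\Psi_n$ and taking imaginary parts gives
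$$\sum_{j\le n}\|\Psi_j\|^2\le C\sqrt{n+1}\,\|\Psi_n\|\|\Psi_{n+1}\| .$$
Since $\sum(n+1)^{-1/2}=\infty$, this forces $\Psi=0$.

Put $g_\varepsilon=g+\varepsilon\rho^2\in\mathcal G_+$. A decreasing family of closed positive forms with closable limit converges to the closure of the limit in the strong resolvent sense [Ka, Thm. VIII.3.11]. So for finite $\Psi\in D(\chi_g)$, the vectors $\Psi_\varepsilon=(1+\chi_{g_\varepsilon})^{-1}(1+\chi_g)\Psi$ satisfy $\Psi_\varepsilon\to\Psi$ and $A_{g_\varepsilon}\Psi_\varepsilon\to(\chi_g+\phi_g)\Psi$. Hence $A_{g_\varepsilon}\to\overline{\chi_g+\phi_g}$ in the strong resolvent sense, and the limit is affiliated with $\mathcal N$. Strong commutativity follows from $J\mathcal NJ\subset\mathcal N'$. $\square$

## 5. A crossing identity

In Sections 5–7 we also allow the sinh-Gordon function. In that case $\mathcal N$ is generated by the $\phi(f)$ with $f$ real and supported in $W_L$, and $\mathcal M=\mathcal N'$ gives Lechner's triple [L03, BL]. The identity in (7), written as in (3) with $\kappa=0$, then holds for finite vectors and all $g\in\mathcal G$. This is because the span of the $f^+$ is dense and boost invariant, and so is a core for $T^{-\pi}$.

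Fix $X\in\mathcal M$. Let $V^m_{l,r}(\eta;\zeta)$ be the $m$-particle component of the vector-valued distribution
$$z(\zeta_r)\cdots z(\zeta_1)\,X\,z^\dagger(\eta_l)\cdots z^\dagger(\eta_1)\Omega .$$
Put $V^{-1}_{l,r}=0$ and $\zeta'=(\zeta_2,\dots,\zeta_r)$. Products over $j$ in (8) run over $2,\dots,r$.

Let $\mathcal T$ be the class of functions that are holomorphic for $|\operatorname{Im}w_j|<2\pi$ and bounded there by $C\prod_j e^{-2|\operatorname{Re}w_j|}$. Apply Cauchy's formula in each variable, with kernel $e^{-(w-w')^2}/(w'-w)$ and $\operatorname{Im}w'=\pm3\pi/2$. This writes any element of $\mathcal T$ as an integral of products of one-variable functions. The integral converges absolutely for the norms $\sup_{|\operatorname{Im}w|\le\pi}e^{|\operatorname{Re}w|}|u(w)|$. We use this representation to extend multilinear expressions from products to $\mathcal T$.

**Lemma 5.** *Let $h(\eta;\zeta)\in\mathcal T$ vanish whenever $\zeta_1-\eta_i\in\{0,-2i\gamma\}$ for some $i$, or $\zeta_1-\zeta_j\in\{-4i\gamma,-6i\gamma\}$ for some $j\ge2$. Then for $\Phi\in\mathcal Q\cap\mathcal H_m$,*
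$$\begin{aligned}\int h(\eta;\theta,\zeta')\langle\Phi,V^m_{l,r}(\eta;\theta,\zeta')\rangle
={}&\int h(\eta;\theta-i\pi,\zeta')\langle\Phi,V^m_{l+1,r-1}(\eta,\theta;\zeta')\rangle\\
&-\int h(\eta;\theta-i\pi,\zeta')\prod_jS(\theta-\zeta_j)\,\langle z(\theta)\Phi,V^{m-1}_{l,r-1}(\eta;\zeta')\rangle\\
&-\kappa\int h(\eta;\theta-3i\gamma,\zeta')\prod_jS(\theta+i\gamma-\zeta_j)\,\langle Z(\theta)\Phi,V^{m-1}_{l,r}(\eta;\theta-i\gamma,\zeta')\rangle .\end{aligned}\tag{8}$$
*All integrals are over real $\eta,\theta,\zeta'$.*

*Proof.* First let $h=\prod v_i(\eta_i)\prod u_j(\zeta_j)$, with no vanishing condition. Apply (7) in the form (3), with $u=u_1$, to the vectors
$$z^\dagger(\bar u_2)\cdots z^\dagger(\bar u_r)\Phi\qquad\text{and}\qquad z^\dagger(v_l)\cdots z^\dagger(v_1)\Omega .$$
Use (1), and its continuation to $\theta-i\gamma$, to move $z(\theta)$ and $Z(\theta)$ through these creation operators. The result is (8), plus terms that come from the first summand of (1). The last line of (8) is defined because $X\mathcal Q\subset\mathcal Q$.

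In each additional term, two of the test functions enter only through one of the products
$$u_1(\theta)v_i(\theta),\quad u_1(\theta-3i\gamma)v_i(\theta-i\gamma),\quad u_1(\theta-3i\gamma)u_j(\theta+i\gamma),\quad u_1(\theta-6i\gamma)u_j(\theta).$$
Now pass to general $h$. In each additional term, perform first the Cauchy integrals for these two variables. This evaluates $h$ on one of the hyperplanes where it vanishes. $\square$

Fix the rational function
$$q(w)=\frac{(w+2i\gamma)(w+4i\gamma)(w+6i\gamma)(w-ib)}{(w+20\pi i)^4},$$
where $b$ is the parameter of the model, or $b=1$ for general $S$. Both $q$ and $1/q$ are bounded on $\mathbb R$.

**Proof of Theorem A(1).** Let $f=f_0\prod_{i<j}q(\theta_i-\theta_j)$, where $f_0$ is a Gaussian in $n$ variables. Apply Lemma 5 with $\Phi=\Omega$ and $h(\eta;\zeta)=f(\eta_1-i\pi,\dots,\eta_l-i\pi,\zeta)$, for $l=0,\dots,n-1$. The last two lines of (8) vanish, and we obtain
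$$\int f\,(X\Omega)_n=\int (T^\pi_{[1,n]}f)\,(JX^*\Omega)_n .$$
The Gaussians span a core for $T^\pi_{[1,n]}$. Multiplication by $\prod q(\theta_i-\theta_j)$ is boundedly invertible and commutes with this operator. Hence $T^\pi_{[1,n]}(X\Omega)_n=(JX^*\Omega)_n$.

Put $\Delta_0^{1/2}=\bigoplus_nT^\pi_{[1,n]}$. We have shown that $J\Delta_0^{1/2}X\Omega=X^*\Omega$. The space $\mathcal M\Omega$ is dense and invariant under the boosts $\Delta_0^{it}$, so it is a core for $\Delta_0^{1/2}$. Thus $J\Delta_0^{1/2}$ is the Tomita operator of $(\mathcal M,\Omega)$. $\square$

## 6. Continuation in many variables

**Proposition 6.** *Let $S$ be a Bullough–Dodd or sinh-Gordon function. For $X\in\mathcal M$ with $\|X\|\le1$, and $1\le r\le k\le n$,*
$$\big\|T^{2\gamma}_{[1,r]}\big(e^{-\theta_1^2-\dots-\theta_r^2}(X\Omega)_n\big)\big\|\le(C^kn)^k .$$

It is essential that no factor $C^{kn}$ appears. We achieve this by keeping all but at most $k$ particles at real rapidities, where $|S|=1$.

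*Proof.* Let $\mathcal K_l=H^{-1}(\mathbb R)^{\otimes l}$, the dual of the Hilbert tensor power of the Sobolev space $H^1(\mathbb R)$. Put
$$\Pi_{l,r}(\eta;\zeta)=\prod_ie^{-\eta_i^2/2}\prod_je^{-\zeta_j^2}\prod_{i,j}q(\eta_i-i\pi-\zeta_j),\qquad W^m_{l,r}=\Pi_{l,r}V^m_{l,r}.$$
Multiplication by $e^{-\eta^2/2}$ is Hilbert–Schmidt from $H^1$ to $L^2$. Hence $W^m_{l,r}\in L^2(\mathbb R^r;\mathcal K_l\otimes\mathcal H_m)$. Define
$$N^m_{l,r}=\|T^{2\gamma}_{[1,r]}W^m_{l,r}\|,\qquad N_r=\max\{N^m_{l,r}:l+r\le k,\ m+r\le n\},$$
where $T$ acts on $\zeta$, and $N^{-1}_{l,r}=0$. Then $N_0\le C^k\sqrt{k!}$. We show by induction on $r$, and for fixed $r$ on $m$, that these numbers are finite, and we bound them.

Each multiplier used below is a product of $O(k)$ functions from a fixed finite list. Each factor depends on at most two variables and is bounded with all its derivatives. Every such multiplier therefore has norm at most $C^k$.

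Put $H=\prod_{j\ge2}q(\zeta_1-\zeta_j)\,W^m_{l,r}$.

*Step 1: continuation in $\zeta'$.* By $S$-symmetry,
$$H=e^{-\zeta_1^2}\prod_iq(\eta_i-i\pi-\zeta_1)\prod_{j\ge2}\frac qS(\zeta_1-\zeta_j)\;z(\zeta_1)W^{m+1}_{l,r-1}(\eta;\zeta').$$
The only possible zero of $S$ in $0\le\operatorname{Im}w\le2\gamma$ is a simple zero at $ib$. So $q/S$ is bounded and holomorphic in this strip. Therefore $\tilde H=T^{2\gamma}_{[2,r]}H$ exists, and
$$\|\tilde H\|\le C^k\sqrt n\,N_{r-1}.\tag{9}$$

*Step 2: Fourier decay in $\zeta_1$.* Let $\hat H(\tau)=\int e^{-i\tau\zeta_1}\tilde H\,d\zeta_1$. This is a vector in $\mathcal X=\mathcal K_l\otimes L^2(\mathbb R^{r-1})\otimes\mathcal H_m$. We claim that for $\tau\ge0$,
$$\|\hat H(\tau)\|\le C^k\sqrt n\,e^{-4\gamma\tau}\big(2N_{r-1}+N^{m-1}_{l,r}\big).\tag{10}$$
Let $v(\eta)$ and $u(\zeta')$ be Gaussians, and put $\tilde u=T^{2\gamma}_{[2,r]}u$. Let $\Phi$ be obtained from $\Omega$ by $m$ creation operators with Gaussian arguments. Lemma 5 applies to
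$$h=h_0\,u(\zeta')\prod_{j\ge2}q(\zeta_1-\zeta_j),\qquad h_0=v(\eta)\,e^{-i\tau\zeta_1}\,\Pi_{l,r}.$$
After shifting $\zeta'$ by $-2i\gamma$, the left side of (8) is the pairing of $\hat H(\tau)$ with $v\otimes\tilde u\otimes\Phi$. These test vectors are total. We write each line on the right of (8) as the same pairing with a vector of $\mathcal X$ that does not depend on $v,u,\Phi$, and we estimate that vector.

*First line.* Here
$$h(\eta;\theta-i\pi,\zeta')=v\,u\,\beta_\tau(\theta)\prod_iq(\eta_i-\theta)\,\Pi_{l+1,r-1}(\eta,\theta;\zeta'),$$
where $\beta_\tau(\theta)=e^{-i\tau(\theta-i\pi)-(\theta-i\pi)^2+\theta^2/2}$. We have $\|\beta_\tau\|_{H^1}\le C(1+\tau)e^{-\pi\tau}\le Ce^{-4\gamma\tau}$. Shifting $\zeta'$ gives a vector of norm at most $C^ke^{-4\gamma\tau}N^m_{l+1,r-1}$.

*Second line.* The integrand is
$$v\,u\,e^{-i\tau(\theta-i\pi)-(\theta-i\pi)^2}\prod_iq(\eta_i-\theta)\prod_{j\ge2}q(\theta-\zeta_j-i\pi)S(\theta-\zeta_j)\;\langle z(\theta)\Phi,W^{m-1}_{l,r-1}\rangle .$$
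The function $q(w-i\pi)S(w)$ is bounded and holomorphic on $0\le\operatorname{Im}w\le2\gamma$, because $q(-4i\gamma)=0$. So we may shift $\zeta'$. The map $\Phi\mapsto z(\cdot)\Phi$ has norm $\sqrt m$ on $\mathcal H_m$. We obtain a vector of norm at most $C^k\sqrt n\,e^{-\pi\tau}N^{m-1}_{l,r-1}$.

*Third line* (absent if $\kappa=0$). Put
$$\Theta(\zeta)=\int h_0(\eta;\zeta_1-2i\gamma,\zeta')\,V^{m-1}_{l,r}(\eta;\zeta)\,d\eta .$$
By (7) and the Cauchy representation, $\Theta\in D(T_1^\gamma)$. Moreover, the quotient
$$\frac{\Pi_{l,r}(\eta;\zeta_1-2i\gamma,\zeta')}{\Pi_{l,r}(\eta;\zeta)}=e^{4i\gamma\zeta_1+4\gamma^2}\prod_i\frac{q(\eta_i-4i\gamma-\zeta_1)}{q(\eta_i-6i\gamma-\zeta_1)}$$
is bounded and holomorphic for $-2\gamma\le\operatorname{Im}\zeta_1\le0$, since the zeros of the denominator cancel. By the induction hypothesis for $m-1$, we therefore also have $\Theta\in D(T^{2\gamma}_{[1,r]})$.

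The third line of (8) is $-\kappa$ times the integral of
$$u(\zeta')\prod_{j\ge2}q(\zeta_1-\zeta_j-2i\gamma)S(\zeta_1-\zeta_j+2i\gamma)\;\langle z(\bar\zeta_1-2i\gamma)\Phi,\Theta(\zeta)\rangle$$
over $\operatorname{Im}\zeta=(-\gamma,0,\dots,0)$. Move $\operatorname{Im}\zeta$ along the straight segment to $(-2\gamma,\dots,-2\gamma)$. This is allowed for three reasons:

- $\Theta$ continues along the segment, by convexity.
- $z(\cdot)\Phi$ lies in $D(T^\gamma)$.
- $q(w-2i\gamma)S(w+2i\gamma)$ is bounded and holomorphic on $-\gamma\le\operatorname{Im}w\le0$, because $q(-2i\gamma)=0$.

At the endpoint, the argument of $z$ is real, and the factor $e^{-i\tau(\zeta_1-2i\gamma)}$ in $\Theta$ has modulus $e^{-4\gamma\tau}$. We obtain a vector of norm at most $C^k\sqrt n\,e^{-4\gamma\tau}N^{m-1}_{l,r}$. This proves (10).

*Step 3: the recursion.* Let $\lambda\ge1$. Split the Plancherel integral for $\|T_1^{2\gamma}\tilde H\|$ at $e^{2\gamma\tau}=\lambda$. Use (9) below this point and (10) above it. Division by $\prod q(\zeta_1-\zeta_j)$ commutes with $T^{2\gamma}_{[1,r]}$ and costs $C^k$. Hence, with $K=C^k\sqrt n$,
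$$N^m_{l,r}\le K\lambda N_{r-1}+K\lambda^{-1}\big(2N_{r-1}+N^{m-1}_{l,r}\big).$$
The choice $\lambda=2K$ gives $N^m_{l,r}\le(2K^2+1)N_{r-1}+\frac12N^{m-1}_{l,r}$. Therefore $N_r\le(4K^2+2)N_{r-1}$. Taking $l=0$ and $m=n-r$ proves the proposition. $\square$

## 7. Modular nuclearity

Let $S$ be regular. Fix $0<a\le\gamma/2$ such that $S$ and $1/S$ are bounded on $|\operatorname{Im}\zeta|\le3a$. For $X\in\mathcal M$ with $\|X\|\le1$, put
$$F=(\Delta^{1/4}X\Omega)_n,\qquad G=e^{-\sum_j\theta_j^2}F,\qquad u_s(\theta)=e^{-s\cosh\theta}.$$
Then $\|F\|\le1$, and by Theorem A(1), $\Xi_n(s)X=u_s^{\otimes n}F$. All constants below are independent of $X$.

Let $k=\lfloor\sqrt n\rfloor$ for the two models of Theorem B, and $k=1$ otherwise. By Proposition 6, or by (7) in the second case,
$$\|T^\gamma_{[1,r]}T^{-\pi/2}_{[1,n]}G\|\le C^n\qquad(0\le r\le k).$$
Replacing $X$ by $X^*$ replaces $G$ by $JG$. So also $\|T^{-\gamma}_{[n-r'+1,n]}T^{\pi/2}_{[1,n]}G\|\le C^n$ for $r'\le k$. Taking the midpoint of the two shifts and interpolating with $\|G\|\le1$ gives
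$$\|T^a_{[1,r]}\,T^{-a}_{[n-r'+1,n]}\,G\|\le C^n\qquad(r+r'\le k).\tag{11}$$
Any one variable can be moved to the first or last position at the cost of fewer than $n$ factors $S$. Also, $u_s(\zeta)e^{\zeta^2}$ is bounded on $|\operatorname{Im}\zeta|\le a$. Hence
$$\|e^{a|P_j|}u_s^{\otimes n}F\|\le C_s^n\qquad(1\le j\le n).\tag{12}$$
We shall use the Birman–Solomyak trace norm bound [Si, Thm. 4.5]:
$$\|f(\theta)g(P)\|_1\le C\sum_{i\in\mathbb Z}\|f\|_{L^2[i,i+1]}\sum_{j\in\mathbb Z}\|g\|_{L^2[j,j+1]}.\tag{13}$$

### Large distances

This part follows the Pauli principle argument of [L08, AL]. Let $Y=\prod_{i<j}\sqrt{-S(\theta_i-\theta_j)}$, using the holomorphic root with value 1 at 0. Then $Yu_1^{\otimes n}F$ is antisymmetric and again satisfies the bound (12). By convexity,
$$\Big\|\prod_je^{a|P_j|/n}\,Yu_1^{\otimes n}F\Big\|\le C^n .$$
By (13), $u_1e^{-a|P|/n}$ has trace norm at most $Cn$. Its $n$-th antisymmetric power thus has trace norm at most $(Cn)^n/n!\le(Ce)^n$. For $s\ge2$ we have $u_s=u_{s-2}u_1u_1$ and $u_{s-2}\le e^{2-s}$, so $\|\Xi_n(s)\|_1\le(Ce^{-s})^n$. This is summable for large $s$, which proves the first claim of Theorem C.

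### All distances

Now let $S$ be a Bullough–Dodd or sinh-Gordon function, and let $n\ge2$. The standard Fourier representation of $s_b$ gives, for $|\operatorname{Im}\zeta|<b$,
$$\log(-S(\zeta))=i\int_{\mathbb R}\sigma(\tau)\frac{\sin\tau\zeta}\tau\,d\tau .$$
Here $\sigma=\sigma_b:=\cosh((\frac\pi2-b)\tau)/\cosh\frac{\pi\tau}2$ for sinh-Gordon, and $\sigma=\sigma_b+\sigma_{b+\pi/3}-\sigma_{\pi/3}$ for Bullough–Dodd. In the second case,
$$1-\sigma(\tau)=\frac{2\cosh\frac{\pi\tau}6\,\big[\cosh\frac{\pi\tau}3-\cosh((\frac\pi3-b)\tau)\big]}{\cosh\frac{\pi\tau}2}.$$
In both cases $\sigma$ decays exponentially, and
$$1-\sigma(\tau)\ge c\min(1,\tau^2).\tag{14}$$

**Lemma 7.** *There is a meromorphic function $\omega$ near the strip $|\operatorname{Im}\zeta|\le a$ with the following properties.*

1. *Its only pole is a simple pole at $0$, and it is bounded on the strip away from $0$.*
2. *For real $\theta$, $|\omega(\theta-ia)|=1$ and $|\omega(\theta+ia)|=|S(\theta+ia)|$.*
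3. *For real $\theta_1,\dots,\theta_n$ and $\ell=1+\frac1n\sum_j|\theta_j|$,*
$$\sum_{i\ne j}\log|\omega(\theta_i-\theta_j)|\ge c\,n^2\ell^{-3}-Cn\log n .$$

*Proof.* Take
$$\omega(\zeta)=\coth\frac{\pi\zeta}{4a}\;\exp\Big(i\int\sigma(\tau)\frac{\sin\tau(\zeta+ia)}{2\tau\cosh a\tau}\,d\tau\Big).$$
The first factor has modulus 1 on both boundary lines. At $\theta+iy$, the logarithm of the modulus of the second factor is
$$-\int\sigma(\tau)\frac{\sinh\tau(y+a)}{2\tau\cosh a\tau}\cos\tau\theta\,d\tau .$$
This gives (1) and (2).

Put $K_\varepsilon(\tau)=\sinh((a-\varepsilon)\tau)/(2\tau\cosh a\tau)$ and take $\varepsilon=a/n$. The Fourier representation of the Green function of the strip gives
$$\log\Big|\coth\frac{\pi\theta}{4a}\Big|\ \ge\ \log\Big|\coth\frac{\pi(\theta+i\varepsilon)}{4a}\Big|=\int K_\varepsilon(\tau)\cos\tau\theta\,d\tau .$$
Since $0\le K_0-K_\varepsilon\le\varepsilon$ and $\sigma\in L^1$, it follows that
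$$\log|\omega(\theta)|\ge\int(1-\sigma)K_\varepsilon\cos\tau\theta\,d\tau-C/n .$$
Summing over $i\ne j$,
$$\sum_{i\ne j}\log|\omega(\theta_i-\theta_j)|\ge\int(1-\sigma)K_\varepsilon\Big(\Big|\sum_je^{i\tau\theta_j}\Big|^2-n\Big)d\tau-Cn .$$
We have $\int(1-\sigma)K_\varepsilon\le C\log n$. By (14), $(1-\sigma)K_\varepsilon$ is nonnegative everywhere and at least $c\tau^2$ for $|\tau|\le1$. Finally, $|\sum_je^{i\tau\theta_j}|\ge n/2$ for $|\tau|\le1/(2\ell)$. Integrating over this interval gives (3). $\square$

**Proof of Theorem B.** Write $\theta'=(\theta_{k+1},\dots,\theta_n)$, and fix signs $\epsilon_1,\dots,\epsilon_k$. Use $S$-symmetry to move the variables with $\epsilon_i=-1$ to the front and those with $\epsilon_i=+1$ to the end. This produces at most $k^2\le n$ factors $S$ among the first $k$ variables, together with the factor
$$\prod_{i:\,\epsilon_i=+1}\ \prod_{j>k}S(\theta_i-\theta_j)^{-1}.\tag{15}$$
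By (11), $G$ therefore continues to $\operatorname{Im}\zeta_i=\epsilon_ia$ for every choice of signs. So for almost every $\theta'$, the function $G(\cdot,\theta')$ lies in the Hardy space of the polystrip $|\operatorname{Im}\zeta_i|<a$, $i\le k$. By Lemma 2 and $S$-symmetry, it vanishes on each hyperplane $\zeta_i=\theta_j$ with $j>k$. Hence
$$G_\omega(\zeta,\theta')=G(\zeta,\theta')\prod_{i\le k<j}\omega(\zeta_i-\theta_j)$$
lies in the same Hardy space.

On $\operatorname{Im}\zeta_i=\epsilon_ia$, the factors $\omega$ cancel the modulus of (15) exactly, by Lemma 7(2). By (11), each of these $2^k$ boundary values of $G_\omega$ has norm at most $C^n$ in $L^2(\mathbb R^n)$. The squared norm at real arguments is at most the mean of the squared boundary norms, because $1\le\prod_i\cosh2aP_i$. Thus
$$\int|G|^2\prod_{i\in I,\,j\notin I}|\omega(\theta_i-\theta_j)|^2\le C^n$$
for $I=\{1,\dots,k\}$. Since $|G|$ is symmetric, the same bound holds for every $k$-element set $I$.

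Average over $I$ and use the inequality of arithmetic and geometric means. Each ordered pair $(i,j)$ occurs with probability $\frac{k(n-k)}{n(n-1)}\asymp n^{-1/2}$. Lemma 7(3) then gives
$$\big\|e^{c\,n^{3/2}\ell^{-3}}G\big\|\le C^n,$$
where $\ell$ is the function of $\theta_1,\dots,\theta_n$ defined there.

On the other hand, Jensen's inequality gives
$$u_s^{\otimes n}e^{\sum_j\theta_j^2}\le C_s^n\exp\big(-\tfrac s2\,n\cosh(\ell-1)\big).$$
Where $\ell\le\log n$, we have $n^{3/2}\ell^{-3}\ge n^{3/2}/\log^3n$. Where $\ell>\log n$, we have $n\cosh(\ell-1)\ge cn^2$. Consequently,
$$\|u_s^{\otimes n}F\|\le C_s^n\exp\big(-c_s\,n^{3/2}/\log^3n\big).\tag{16}$$

It remains to pass to the nuclear norm. Let $\Lambda=\prod_j(1+P_j^2)$. Since $\Lambda^2\le(Cn)^{4n}\sum_je^{a|P_j|}$, inequality (12) gives
$$\|\Lambda u_s^{\otimes n}F\|^2\le\|\Lambda^2u_s^{\otimes n}F\|\,\|u_s^{\otimes n}F\|\le(C_sn)^{4n}\,\|u_s^{\otimes n}F\|.$$
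Now
$$\Xi_n(2s)X=\big(u_s(1+P^2)^{-1}\big)^{\otimes n}\,\Lambda u_s^{\otimes n}F,$$
and $u_s(1+P^2)^{-1}$ is trace class by (13). So $\Xi_n(2s)$ is nuclear, also for $n=1$. By (16),
$$\|\Xi_n(2s)\|_1\le(C_sn)^{2n}\exp\big(-\tfrac12c_s\,n^{3/2}/\log^3n\big)\qquad(n\ge2).$$
This is the asserted bound, after changing the constants. Summing over $n$ shows that $\Xi(2s)$ is nuclear for every $s>0$. $\square$

## 8. Scattering theory

Let $S\in\mathcal S$ be regular. By Section 7 the vacuum is cyclic for the local operators. The mass shell is isolated, so Haag–Ruelle theory applies. We recall the facts we need [H, A].

For bounded $X$, and $\tilde h\in C_c^\infty(\mathbb R^2)$ supported near the mass shell, put
$$X_t=\int h_t(x)\,U(x)XU(x)^*d^2x,\qquad h_t(x)=\int\tilde h(p)\,e^{i(p_0-\sqrt{1+p_1^2})t-ip\cdot x}\frac{d^2p}{(2\pi)^2}.$$
Then $X_t\Omega=\tilde h(p(\cdot))(X\Omega)_1$, and $\|h_t\|_{L^1}$ grows at most polynomially. Let $\mathcal V$ be any neighborhood of the velocity support $\{(1,p_1/\sqrt{1+p_1^2}):p\in\operatorname{supp}\tilde h\}$. Up to an $L^1$ error $O(|t|^{-\infty})$, the function $h_t$ is supported in $t\mathcal V$.

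For local operators $B_j$ and disjoint velocity supports, $B_{1,t}\cdots B_{n,t}\Omega$ converges faster than any power as $t\to\pm\infty$. The limits are the scattering states $(\psi_1\times\dots\times\psi_n)^{\rm out/in}$, where $\psi_j=B_{j,t}\Omega$.

**Proposition 8.** *Let $\psi_j\in C_c^\infty(\mathbb R)$ be supported in disjoint compact intervals $I_1<\dots<I_n$. Then*
$$(\psi_1\times\dots\times\psi_n)^{\rm out}=z^\dagger(\psi_1)\cdots z^\dagger(\psi_n)\Omega,\qquad(\psi_1\times\dots\times\psi_n)^{\rm in}=z^\dagger(\psi_n)\cdots z^\dagger(\psi_1)\Omega .$$

*Proof.* As in [BBS, L08], we create the rightmost particle with a wedge-local operator. The fields $\tilde\phi$ are not expected to be temperate [CT], so we use a resolvent.

Averaging an operator over boosts with a smooth bump function convolves its one-particle wave function with that bump. By cyclicity, there are therefore local $B_j$ such that $(B_j\Omega)_1$ is smooth and nowhere zero on $I_j$.

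Let $R$ be the resolvent in Proposition 4, with $h=\rho^2$. As $\mu\to\infty$, $\mu^2(R\Omega)_1\to-h(\cdot+3i\gamma)$ in $L^2$, and this limit has no zeros. So for large $\mu$, a suitable boost average $X\in\mathcal M$ of $R$ has $(X\Omega)_1$ smooth and nowhere zero on $I_n$. We can now choose the functions $\tilde h$, with ordered velocity supports, so that $B_{j,t}\Omega=\psi_j$ and $X_t\Omega=\psi_n$.

As $t\to+\infty$, the essential localization region of $B_{j,t}$ for $j<n$ lies spacelike to the left of that of $X_t$. Thus $[B_{j,t},X_t]=O(t^{-\infty})$. By induction on $n$ and rapid convergence,
$$(\psi_1\times\dots\times\psi_n)^{\rm out}=\lim B_{1,t}\cdots B_{n-1,t}X_t\Omega=\lim X_t\,z^\dagger(\psi_1)\cdots z^\dagger(\psi_{n-1})\Omega .$$
Let $E_m$ be the projection onto $\mathcal H_m$. It suffices to show that $E_m[X_t,z^\dagger(\psi_j)]E_l\to0$ for all $m,l$ and all $j<n$.

The adjoint of (5) bounds $\|E_m[X,z^\dagger(\psi)]E_l\|$ by $C\|e^{-\gamma P}\psi\|$. It is also trivially bounded by $C_{m,l}\|\psi\|$. Splitting $\psi$ at $P=0$ gives
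$$\|E_m[U(x)XU(x)^*,z^\dagger(\psi_j)]E_l\|\le C_{m,l}\,\big\|\min(1,e^{-\gamma P})\,e^{-ip\cdot x}\psi_j\big\| .$$
Let $\mathcal V$ be a small neighborhood of the velocity support of $X_t$. For $x\in t\mathcal V$ and $\theta\in I_j$, the phase $-p(\theta)\cdot x$ has derivative $x_1\cosh\theta-x_0\sinh\theta\ge c|t|$. Repeated integration by parts shows that the spectral part of $e^{-ip\cdot x}\psi_j$ in $P\le c|t|/2$ is $O(|t|^{-\infty})$. So the right side above is $O(|t|^{-\infty})$, uniformly for $x\in t\mathcal V$. This proves the first formula.

For $t\to-\infty$, the rightmost particle is $\psi_1$. Let $X_t$ create $\psi_1$, and apply the same argument with $j>1$. $\square$

Restriction to $\theta_1<\dots<\theta_n$, multiplied by $\sqrt{n!}$, identifies both $\mathcal H_n$ and the bosonic $n$-particle space with $L^2$ of that region. Under this identification, the two vectors in Proposition 8 become
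$$\prod_j\psi_j(\theta_j)\qquad\text{and}\qquad\prod_{i<j}S(\theta_j-\theta_i)\prod_j\psi_j(\theta_j).$$
Both families are total. Hence the wave operators $V_{\rm out},V_{\rm in}$ are unitary, and $V_{\rm out}^*V_{\rm in}$ is multiplication by $\prod_{i<j}S(|\theta_i-\theta_j|)$. This completes the proof of Theorem C. $\square$
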